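\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Sp}{Sp}

\title{Marks and Matroids for Capacitated Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Altinkemer and Gavish showed in 1988 that the metric capacitated minimum spanning tree problem can be approximated within a factor of $3$ for equal demands and $4$ for arbitrary demands. We lower these factors to $2$ and $7/3$. The proof writes each solution of the classical linear programming relaxation as a convex combination of \emph{marked} spanning trees, which are restricted by a second matroid, so that every vertex is marked with probability equal to its demand. The resulting algorithm is deterministic, combinatorial and strongly polynomial. For equal demands we also determine the integrality gap of the relaxation: it is exactly $2$, with or without rounded capacity and multistar inequalities.

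\smallskip
\noindent{\footnotesize {\bf keywords}: capacitated minimum spanning tree, open vehicle routing, matroid intersection, approximation algorithm, integrality gap}
\end{abstract}

\section{Introduction}

Altinkemer and Gavish~\cite{AG} gave constant factor approximation algorithms for the metric \emph{capacitated minimum spanning tree problem} (CMST). In this problem terminals with demands have to be joined to a root by a cheapest tree in which no subtree hanging from the root has more demand than a given capacity. The problem goes back to Esau and Williams~\cite{EW} and is NP-hard~\cite{Pap}. The ratios of~\cite{AG} are $3-2/Q$ for unit demands and capacity $Q$, and $4$ for arbitrary demands. Jothi and Raghavachari~\cite{JR} improved them for geometric instances, for example to $2.9$ and $3.1548$ in the Euclidean plane. For general metrics and unbounded capacity, $3$ and $4$ have to our knowledge remained the best ratios.

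We prove the ratios $2-1/Q$ and $7/3$ in every metric. Both hold with respect to the linear program given by the spanning tree polytope and the fractional capacity inequalities. For unit demands we give a matching lower bound, so the integrality gap is exactly $2$. For arbitrary demands we do not determine the gap; it lies between $2$ and $7/3$.

The form of our decomposition theorem is modeled on the work of Schalekamp, Seb\H{o}, Traub and van Zuylen~\cite{SSTZ} on the $s$--$t$ path TSP, which builds on~\cite{Gao,GV}. They express an LP solution as a convex combination of spanning trees that are bases of more restrictive matroids. Each cut of a chain is then crossed in a favorable way by a fraction of the trees that can be read off from the LP, and these trees need no parity correction on that cut. Our chain consists of the balls around the root, and our trees have to be doubled. A second matroid supplies the right number of disjoint paths, for all cuts of the chain at once, that can be exempted from doubling. The role played by matroid partition in~\cite{SSTZ} is taken here by matroid intersection.

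The closest algorithmic work is that of Zhao and Xiao~\cite{ZX}. They construct a tour by weighted matroid parity, and obtain the ratios $2$ and $2+\ln 2+\varepsilon$ for splittable and unsplittable capacitated vehicle routing (see also Wang~\cite{Wang}). Our ratio for unit demands is the counterpart of their factor $2$ for trees. It does not follow from their ratio, because passing from trees to closed tours can double the optimum. Three further ingredients have earlier sources. Rathinam and Sengupta~\cite{RS} used two matroids to find forests containing disjoint depot--terminal paths, which yield routes when the other edges are doubled. Comparing the length of a path with the distance from the root to its end is central in~\cite{FS,BTV}. Finally, we cut paths into pieces by the averaging method of~\cite{HR,AG}, and for arbitrary demands we use the reserve capacity of Friggstad, Mousavi, Rahgoshay and Salavatipour~\cite{FMRS}. The factor $7/3$ comes from combining this reserve with the exact marking probabilities: a large demand is expensive to fit in, but it is proportionally more often the last one on its path, where it can use the reserve.

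Section~\ref{sec:marks} defines marked trees, proves the decomposition theorem, and reduces the upper bounds to a lemma about a single marked tree. Section~\ref{sec:cut} proves that lemma and describes the algorithm. Section~\ref{sec:gap} contains the lower bound. The following notation is used throughout.

Let $V$ be a finite set of \emph{terminals}, $r\notin V$ the \emph{root}, and $G=(V\cup\{r\},E)$ the complete graph. The costs $c\in\R^E_{\ge0}$ satisfy the triangle inequality, and $d_v:=c(r,v)$ for $v\in V$. We scale the capacity to $1$, so the \emph{demands} form a vector $q\in[0,1]^V$. By \emph{unit demands} we mean that $q_v=1/Q$ for all $v$, where $Q$ is a positive integer. For a vector $z$ and a set $A$ of its indices, $z(A):=\sum_{a\in A}z_a$. The incidence vector of $A$ is $\chi^A$, and $c(x):=\sum_{e\in E}c_ex_e$. For $S\subseteq V$, let $E(S)$ be the set of edges with both ends in $S$, and $E(S,V\setminus S)$ the set of edges between $S$ and the other terminals. We write $\Sp(G)$ for the spanning tree polytope of $G$.

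The \emph{branches} of a spanning tree $T$ are the vertex sets of the components of $T-r$. The tree is \emph{feasible} if $q(W)\le1$ for each branch $W$, and the CMST asks for a feasible tree of minimum cost. A feasible tree induces on any $S\subseteq V$ a forest with at least $q(S)$ components. Its incidence vector therefore lies in
\[
 P:=\bigl\{x\in\Sp(G):\ x(E(S))\le |S|-q(S)\ \text{ for all } S\subseteq V\bigr\}.
\]
The relaxation that we study is $\min\{c(x):x\in P\}$; see~\cite{AHM,Hall} for these inequalities and their strengthenings.

\section{Marks, Layers and Matroids}\label{sec:marks}

A \emph{marked tree} is a pair $(T,B)$, where $T$ is a spanning tree of $G$ and $B\subseteq V$ contains at most one terminal of each branch of $T$. The tree $T$ need not be feasible. We call the elements of $B$ \emph{marks}, and the path of $T$ from $r$ to a mark its \emph{spine}. The spines are edge-disjoint, and the spine of $b$ costs at least $d_b$. Hence
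\begin{equation}\label{eq:spines}
 d(B)\le c(T).
\end{equation}

To see how many spines one should ask for, consider the chain of \emph{layers} $V_t:=\{v\in V:d_v>t\}$ for $t\ge0$. At least $q(V_t)$ branches of a feasible tree reach $V_t$, which gives the usual radial lower bound
\[
 R:=\int_0^\infty q(V_t)\,dt=\sum_{v\in V}q_vd_v .
\]
For unit demands, the algorithm of~\cite{AG} doubles a spanning tree and then pays $R$ for new edges at the root. Spines do not have to be doubled, which saves $d(B)=\int_0^\infty|B\cap V_t|\,dt$. So if on average $q(V_t)$ spines end in $V_t$, for every $t$, the saving pays for the new edges. This leads to our main result.

\begin{theorem}\label{thm:main}
For every $x\in P$ there is a feasible tree of cost at most
\begin{itemize}
\item[(i)] $(2-\frac1Q)\,c(x)$ in the case of unit demands,
\item[(ii)] $\frac73\,c(x)$ in the case of arbitrary demands.
\end{itemize}
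A tree satisfying the bound for all $x\in P$ can be found in strongly polynomial time.
\end{theorem}

We derive it from two statements. The first says that the capacity inequalities are exactly the condition under which the marks can be distributed according to the demands.

\begin{theorem}\label{thm:decomp}
A vector $x\in\R^E$ lies in $P$ if and only if there are marked trees $(T_j,B_j)$ and coefficients $\lambda_j>0$ such that
\[
 \sum_j\lambda_j=1,\qquad \sum_j\lambda_j\chi^{T_j}=x,\qquad \sum_j\lambda_j\chi^{B_j}=q .
\]
\end{theorem}

The second bounds the cost of making one marked tree feasible. Put
\begin{align*}
 \Phi_1(T,B)&:=\Bigl(1-\frac1Q\Bigr)\bigl(2c(T)-d(B)\bigr)+R,\\
 \Phi_2(T,B)&:=2c(T)-d(B)+\frac43R+\frac43\Bigl(\sum_{v\in V}q_v^2d_v-\sum_{b\in B}q_bd_b\Bigr),
\end{align*}
where $\Phi_1$ is defined for unit demands only.

\begin{lemma}\label{lem:cut}
Given a marked tree $(T,B)$, one can find in strongly polynomial time a feasible tree of cost at most $\Phi_2(T,B)$ and, for unit demands, one of cost at most $\Phi_1(T,B)$.
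\end{lemma}

The bounds of Theorem~\ref{thm:main} follow by averaging. Decompose $x\in P$ as in Theorem~\ref{thm:decomp}. The trees that mark a terminal $v$ have total coefficient $q_v$, so
\[
 \sum_j\lambda_jc(T_j)=c(x),\qquad \sum_j\lambda_jd(B_j)=R,\qquad
 \sum_j\lambda_j\sum_{b\in B_j}q_bd_b=\sum_{v\in V}q_v^2d_v .
\]
The first two equations and~\eqref{eq:spines} give $R\le c(x)$. The third shows that the last term of $\Phi_2$ has average zero. Thus
\begin{align}
 \sum_j\lambda_j\Phi_1(T_j,B_j)&=\Bigl(2-\frac2Q\Bigr)c(x)+\frac RQ\ \le\ \Bigl(2-\frac1Q\Bigr)c(x),\label{eq:avg1}\\
 \sum_j\lambda_j\Phi_2(T_j,B_j)&=2c(x)+\frac R3\ \le\ \frac73\,c(x).\label{eq:avg2}
\end{align}
In each case some marked tree is no worse than the average, and we apply Lemma~\ref{lem:cut} to it. The running time is treated at the end of Section~\ref{sec:cut}.

For Theorem~\ref{thm:decomp} we need two polyhedral results of Edmonds~\cite{Edm}; see also \cite[Chapters 41 and 50]{Sch}. For a matroid $M$, let $I(M)$ be the convex hull of the incidence vectors of its independent sets.

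\begin{lemma}[Edmonds]\label{lem:edmonds}\leavevmode
\begin{itemize}
\item[(a)] If $M$ is the cycle matroid of a graph, then $I(M)$ consists of the nonnegative vectors whose sum over the edges inside $U$ is at most $|U|-1$, for every nonempty vertex set $U$.
\item[(b)] If $M_1$ and $M_2$ are matroids on the same ground set, then $I(M_1)\cap I(M_2)$ is the convex hull of the incidence vectors of their common independent sets.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
We define two matroids on the disjoint union $E\cup V$. Let $M_1$ be the direct sum of the cycle matroid of $G$ and the free matroid on $V$. For the second, let $G'$ be the graph obtained from $G-r$ by adding a new vertex $r'$ and an edge $r'v$ for every terminal $v$. We identify this edge with the element $v$ of the ground set. Let $M_2$ be the direct sum of the cycle matroid of $G'$ and the free matroid on the edges of $G$ at $r$.

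Let $T$ be a spanning tree of $G$ and $B\subseteq V$. Then $T\cup B$ is independent in $M_1$. It is independent in $M_2$ exactly when joining $r'$ to the vertices of $B$ creates no cycle with the forest $T-r$, that is, when no branch contains two elements of $B$. So the marked trees are the common independent sets with $|V|$ elements in $E$.

Suppose $x\in P$. The vector $(x,q)$ lies in $I(M_1)$, since $x\in\Sp(G)$ and $q\in[0,1]^V$. To see that it lies in $I(M_2)$, note first that $0\le x_e\le1$ on the edges at $r$. The inequalities of Lemma~\ref{lem:edmonds}(a) for $G'$ are of two kinds. For $\emptyset\ne U\subseteq V$ they read $x(E(U))\le|U|-1$, and they hold because $x\in\Sp(G)$. For $U=S\cup\{r'\}$ with $S\subseteq V$ they read
\begin{equation}\label{eq:cap}
 x(E(S))+q(S)\le|S|,
\end{equation}
and these are the capacity inequalities. By Lemma~\ref{lem:edmonds}(b), $(x,q)$ is a convex combination of common independent sets, with positive coefficients. Each of these sets meets $E$ in a forest of $G$, hence in at most $|V|$ elements. As $x(E)=|V|$, each meets $E$ in exactly $|V|$ elements, and so it is a marked tree.

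Conversely, if $(x,q)$ is a convex combination of marked trees, then $x\in\Sp(G)$ and $(x,q)\in I(M_2)$. Therefore~\eqref{eq:cap} holds for all $S\subseteq V$, and $x\in P$.
\end{proof}

\section{Cutting up a Branch}\label{sec:cut}

It remains to prove Lemma~\ref{lem:cut}. We turn each branch into a path that ends at its mark, and then cut this path into pieces of demand at most $1$.

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Marking a terminal in an unmarked branch increases neither $\Phi_1$ nor $\Phi_2$. So we may assume that every branch has a mark. Fix a branch $W$ with mark $b$, and let $T_W$ be the subtree of $T$ on $W\cup\{r\}$.

\begin{claim}\label{cl:path}
There is a path $H$ from $r$ to $b$ with vertex set $W\cup\{r\}$ and $c(H)\le2c(T_W)-d_b$.
\end{claim}

Double the edges of $T_W$ that are not on the spine of $b$. The result is a connected multigraph of cost at most $2c(T_W)-d_b$, and its only vertices of odd degree are $r$ and $b$. Take an Euler trail from $r$ to $b$. Keep its first vertex, its last vertex, and one occurrence of each vertex of $W\setminus\{b\}$, and skip all other occurrences. By the triangle inequality this does not increase the cost, which proves Claim~\ref{cl:path}.

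\smallskip
Let $r=v_0,v_1,\ldots,v_n=b$ be the vertices of $H$ in order, and write $q_i$ and $d_i$ for $q_{v_i}$ and $d_{v_i}$. To \emph{cut at $i$}, where $1\le i\le n$, means to replace the edge $v_{i-1}v_i$ by $rv_i$. (For $i=1$ this changes nothing.) Cutting at any set of indices gives a tree on $W\cup\{r\}$ whose branches are intervals of the sequence $v_1,\ldots,v_n$. We call this tree a \emph{splitting} of $H$ if each of these intervals has demand at most $1$.

\begin{claim}\label{cl:unit}
For unit demands, $H$ has a splitting of cost at most $(1-\frac1Q)c(H)+\sum_{i=1}^nq_id_i$.
\end{claim}

Choose a residue modulo $Q$ uniformly at random, and cut at all indices with this residue. No interval has more than $Q$ terminals. Each edge $v_{i-1}v_i$ is kept with probability $1-1/Q$, and is replaced by an edge of cost $d_i$ with probability $1/Q=q_i$. So the expected cost equals the bound of Claim~\ref{cl:unit}.

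\smallskip
For arbitrary demands, the important feature of the next bound is the discount for the last terminal.

\begin{claim}\label{cl:general}
For arbitrary demands, $H$ has a splitting of cost at most
\[
 c(H)+\frac43\Bigl(\sum_{i=1}^n(q_i+q_i^2)\,d_i-q_nd_n\Bigr).
\]
\end{claim}

Put $\sigma_0:=0$ and $\sigma_i:=q_1+\cdots+q_i$. Choose $\theta\in[0,\frac34)$ uniformly at random, and let $\Gamma:=\theta+\frac34\Z$. Call an index $i\in\{1,\ldots,n\}$
\begin{itemize}
\item \emph{closing} if $\Gamma$ meets $(\sigma_{i-1},\sigma_i]$,
\item \emph{overflowing} if $\Gamma$ meets $(\sigma_{i-1},\sigma_i-\frac14]$, an interval that is empty when $q_i\le\frac14$.
\end{itemize}
Cut at each $i\in\{2,\ldots,n\}$ for which $i-1$ is closing or $i$ is overflowing.

We first check that this gives a splitting. An interval with one terminal has demand at most $1$. Consider an interval $v_f,\ldots,v_\ell$ with $f<\ell$. We did not cut at $f+1,\ldots,\ell$. Hence none of $f,\ldots,\ell-1$ is closing, and $\ell$ is not overflowing. So $\Gamma$ misses both $(\sigma_{f-1},\sigma_{\ell-1}]$ and $(\sigma_{\ell-1},\sigma_\ell-\frac14]$, and therefore it misses $(\sigma_{f-1},\sigma_\ell-\frac14]$. Every half-open interval of length $\frac34$ meets $\Gamma$. It follows that the demand $\sigma_\ell-\sigma_{f-1}$ is less than $1$.

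Next we bound the cost. Cutting at $i\ge2$ adds $d_i-c(v_{i-1},v_i)$. This is at most $d_i$, and by the triangle inequality it is also at most $d_{i-1}$. We use the bound $d_{i-1}$ if $i-1$ is closing, and the bound $d_i$ otherwise. The total increase is thus at most
\[
 \sum_{i<n,\ i\text{ closing}}d_i\ +\sum_{i\text{ overflowing}}d_i .
\]
The set $\Gamma$ meets a fixed interval of length $a$ with probability at most $\frac43a$. So $i$ is closing with probability at most $\frac43q_i$, and it is overflowing with probability at most
\[
 \tfrac43\max\{q_i-\tfrac14,\,0\}\ \le\ \tfrac43q_i^2 ,
\]
where we used $(q_i-\frac12)^2\ge0$. The expected increase is at most $\frac43\sum_{i<n}q_id_i+\frac43\sum_{i\le n}q_i^2d_i$, and Claim~\ref{cl:general} follows.

\smallskip
To finish, take a cheapest splitting of $H$. It can be computed by dynamic programming over the prefixes of $v_1,\ldots,v_n$ with $O(n^2)$ arithmetic operations, since the cost of a splitting is a sum over its intervals. The union of these splittings over all branches $W$ is a feasible tree. The trees $T_W$ partition the edges of $T$, and the last terminals of the paths are exactly the elements of $B$. Summing Claims~\ref{cl:path} and~\ref{cl:unit} over the branches gives the bound $\Phi_1(T,B)$. Summing Claims~\ref{cl:path} and~\ref{cl:general} gives $\Phi_2(T,B)$.
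\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the algorithm is missing. Let $\Phi$ be $\Phi_1$ in case~(i) and $\Phi_2$ in case~(ii). Up to an additive constant, $\Phi(T,B)$ equals $w(T\cup B)$ for an explicit vector $w\in\R^{E\cup V}$. Let $N:=1+\sum_{a\in E\cup V}|w_a|$. Give each $e\in E$ the weight $N-w_e$ and each $v\in V$ the weight $-w_v$. A common independent set of $M_1$ and $M_2$ of maximum weight can be found by a combinatorial, strongly polynomial algorithm~\cite{Frank}. By the choice of $N$, this set has as many elements in $E$ as possible, namely $|V|$. It is therefore a marked tree, and it minimizes $\Phi$ among all marked trees. By~\eqref{eq:avg1} and~\eqref{eq:avg2}, applying Lemma~\ref{lem:cut} to it gives the stated bound for every $x\in P$.
\end{proof}

The algorithm thus consists of one weighted matroid intersection and one dynamic program per branch. It does not solve the linear program or compute the convex combination.

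Its output is a union of paths starting at the root. Such unions are the solutions of the \emph{open} capacitated vehicle routing problem, in which any number of vehicles may be used and they do not return to the depot. Every solution of that problem is a feasible tree, so the ratios $2-1/Q$ and $7/3$ hold for it as well.

\section{The Integrality Gap}\label{sec:gap}

For unit demands, the relaxation is commonly strengthened by the \emph{rounded capacity} and \emph{multistar} inequalities~\cite{AHM,Hall}. With $\kappa(S):=|S|-x(E(S))$, these are
\begin{equation}\label{eq:strong}
 \kappa(S)\ge\bigl\lceil |S|/Q\bigr\rceil
 \qquad\text{and}\qquad
 Q\,\kappa(S)\ge|S|+x(E(S,V\setminus S))
 \qquad\text{for all } S\subseteq V .
\end{equation}
For a feasible tree, $\kappa(S)$ is the number of components of the forest induced on $S$. Each component, together with the terminals adjacent to it in the tree, has at most $Q$ vertices, so both families are valid. Let $P'$ be the set of points of $P$ that satisfy~\eqref{eq:strong}.

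\begin{proposition}\label{prop:gap}
Over all metric instances with unit demands, the supremum of the ratio between the optimum and $\min\{c(x):x\in P\}$ is exactly $2$. The same is true with $P'$ in place of $P$.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:main}(i) gives the upper bound for $P$, and hence for $P'\subseteq P$. It suffices to prove the lower bound for $P'$.

Let $k\ge2$ and $Q:=k^2$. The terminals are a \emph{hub} $h$ and $Q-1$ disjoint \emph{groups} of $k$ terminals each. Edges inside a group cost $0$, edges between $h$ and a group cost $1$, and all other edges cost $2$. The triangle inequality holds.

In a feasible tree, the branch of $h$ contains at most $k-1$ entire groups. So at least $k^2-k$ groups have a terminal in another branch. The path from such a terminal to $r$ avoids $h$, and therefore leaves the group by an edge of cost $2$. This edge joins a member of the group to its parent, so different groups give different edges. The optimum is thus at least $2(k^2-k)$.

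Now choose a \emph{center} in each group. Let $x_e:=1$ for $e=rh$ and for the edges joining a center to the other members of its group. For each center $a$, let $x_{ha}:=1-\frac1k$ and $x_{ra}:=\frac1k$. All other entries are $0$. Then $x$ is a convex combination of two spanning trees, one joining all centers to $h$ and one joining them all to $r$, and
\[
 c(x)=2+(k^2-1)\bigl(1+\tfrac1k\bigr).
\]
The ratio $2(k^2-k)/c(x)$ tends to $2$ as $k\to\infty$. So it remains to verify~\eqref{eq:strong}, which also implies the capacity inequalities of $P$.

Let $S\subseteq V$. Suppose that $S$ contains $j$ centers, and $p$ terminals from groups whose center is not in $S$. Consider the sum $|S|+x(E(S,V\setminus S))$, leaving aside the hub and its edges for the moment. A group with its center in $S$ contributes exactly $k$ to this sum, and each of the $p$ other terminals contributes $2$.

If $h\notin S$, then $\kappa(S)=j+p$, and the edges at the hub contribute at most $j$. Hence
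\[
 |S|+x(E(S,V\setminus S))\le(k+1)j+2p\le Q\,\kappa(S).
\]
In particular $\kappa(S)\ge|S|/Q$. Since $\kappa(S)$ is an integer, the rounded inequality holds too.

If $h\in S$, then $\kappa(S)=1+j/k+p$, and the hub and its edges together contribute at most $1+(Q-1)=Q$. Hence
\[
 |S|+x(E(S,V\setminus S))\le Q+kj+2p\le Q\,\kappa(S).
\]
Moreover $|S|-1\le kj+p$, so $\kappa(S)\ge1+(|S|-1)/Q\ge\lceil|S|/Q\rceil$.
\end{proof}

Proposition~\ref{prop:gap} does not exclude an approximation ratio below $2$, but such a ratio would need a stronger lower bound than the minimum over $P'$.

\end{document}
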